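# Arithmetic Siegel–Weil in arbitrary signature: geometric local-to-global

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen reduced the heights of Kudla–Rapoport special $1$-cycles on unitary Shimura varieties of signature $(n-1,1)$ to local quantities. We prove a local-to-global formula in every signature $(a,b)$, for positive definite matrices of every size $m\le a$. It holds for every Hermitian lattice and at every prime unramified in the imaginary quadratic field, including $2$. Where the lattice is self-dual, we identify the local factor with a derivative of a local density. For special $1$-cycles we also treat the Archimedean place, and the horizontal part at ramified primes. This gives an arithmetic Siegel–Weil formula in arbitrary signature, modulo logarithms of bad primes.

## 1. Introduction

The main theorem of Chen's paper [Ch] concerns special $1$-cycles in signature $(n-1,1)$. It writes the contribution of a prime $p$ to their heights as a local intersection number times a mass away from $p$. The lattice must be self-dual at $p$, and $p$ must be odd or split. We extend the theorem to all signatures and codimensions, and we compute the local factor.

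### 1.1. Special cycles

Fix an imaginary quadratic field $F$, with quadratic character $\eta$. Let $L$ be any Hermitian $\mathcal O_F$-lattice of signature $(a,b)$ with $a,b\geq1$. Put $n=a+b$ and $V=L_{\mathbb Q}$, and fix a small level $K\subseteq U(\hat L)$. Fix an elliptic curve $A_0$ with $\mathcal O_F$-action of signature $(1,0)$ over the integers of a large number field $E$. The Shimura variety $\mathrm{Sh}$ over $E$ parameterizes quasi-polarized abelian varieties $A$ with $\mathcal O_F$-action of signature $(a,b)$ and a $K$-orbit of isometries $\mathrm{Hom}_{\mathcal O_F}(\hat TA_0,\hat TA)\cong\hat L$.

A *model* is a normal flat projective scheme $\mathcal M$ with a semi-abelian scheme $G$ extending $A$. We require $\mathrm{Sh}$ to be dense, and to be the locus in the generic fiber where $G$ is abelian. Our numbers will not depend on the model. Away from ramified primes we have $\mathrm{Lie}\,G=\mathcal L^+\oplus\mathcal L^-$, with ranks $a$ and $b$.

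Let $T\in\mathrm{Herm}_m(\mathbb Q)$ be positive definite, with $1\le m\le a$, and put $r=n-m$. Following [KR], let $\mathcal Z(T)\to\mathcal M$ parameterize $\mathcal O_F$-linear homomorphisms $x\colon A_0^m\to G$ with Gram matrix $T$. Away from ramified primes it has a virtual class $[\mathcal Z(T)]^{\rm vir}$ of dimension $(a-m)b+1$ (Section 2; compare [Ma]). Set
$$\theta=c_{b-1}(\mathcal L^-)^{a-m},\qquad \mathrm{vol}(T)=\deg\big(c_{a-m}(\mathcal L^+)\,\theta\cap[\mathcal Z(T)_{\mathbb C}]^{\rm vir}\big).$$

### 1.2. Global decomposition

Let $p$ be unramified in $F$. Put $k=\overline{\mathbb F}_p$ and $\mathrm{val}(T)=v_p(\det T)$. At a place above $p$, the curve $A_0$ and the variety $\mathrm{Sh}$ descend to $\breve{\mathbb Z}_p$ and $\breve{\mathbb Q}_p$, and we use a model over $\breve{\mathbb Z}_p$. Let
$$\mathcal D(T)\subseteq\mathcal Z(T)\times\mathbb P^{m-1}$$
be the zero scheme of $\mathrm{Lie}(x)\colon\mathcal O(-1)\to\mathcal L^+$. It has no points in characteristic $0$. By the Thom–Porteous formula, its virtual class pushes forward to $c_{a-m+1}(\mathcal L^+)\cap[\mathcal Z(T)]^{\rm vir}$. Define
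$$\mathrm{Int}_{p,\rm global}(T)=\Big(\deg\big(\theta\cap[\mathcal D(T)]^{\rm vir}\big)-\tfrac12\mathrm{val}(T)\,\mathrm{vol}(T)\Big)\log p. \tag{1.1}$$

Suppose $m=a$. Then $[\mathcal Z(T)]^{\rm vir}$ is a $1$-cycle, and $\mathrm{vol}(T)$ counts its complex points. Give $\mathcal L=\det\mathcal L^+\otimes(\mathrm{Lie}\,A_0)^{-m}$ the metric induced by $V$. The section $\det\mathrm{Lie}(x)$ has norm $\det(T)^{1/2}$ at every complex point, and $[\mathcal D(T)]^{\rm vir}$ pushes forward to its divisor. So (1.1) is the contribution of $p$ to the height of the cycle with respect to $\mathcal L$, normalized by $[E:\mathbb Q]^{-1}$.

In this case (1.1) is the sum of a horizontal and a vertical term,
$$\mathrm{Int}_{\mathscr H,p,\rm global}(T)=\sum_{z\in\mathcal Z(T)(\mathbb C_p)}\Big(v_p(\det\mathrm{Lie}\,x_z)-\tfrac12\mathrm{val}(T)\Big)\log p,$$
$$\mathrm{Int}_{\mathscr V,p,\rm global}(T)=\deg\big(c_1(\mathcal L)\cap\mathcal Z(T)_{\mathscr V,p}\big)\log p.$$
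Here $\mathcal Z(T)_{\mathscr V,p}$ is the virtual class minus the closure of the generic fiber. The horizontal term also makes sense at ramified primes, with $\mathcal L^+$ the saturated eigenmodule.

### 1.3. Local-to-global: non-Archimedean

For each prime $\ell$, set
$$d_\ell(T)=|\det T|_\ell^{-r}\cdot\mathrm{vol}\{x\in L_\ell^m:(x,x)=T\},$$
where the volume is the usual representation density. The mass formula (Proposition 2.3) gives $\mathrm{vol}(T)=(-1)^{(a-m)b}C\prod_\ell d_\ell(T)$, with $C$ independent of $T$. Write $\mathrm{vol}^{(p)}(T)$ for this expression with the factor at $p$ omitted.

Suppose $p$ is unramified and $L_p$ is self-dual. The normalized Siegel series $\mathrm{Den}(X,T)$ of [LZ, §3] is the polynomial for which
$$d_p(T,s):=d_p(1_m)\,p^{(r+s)\mathrm{val}(T)}\,\mathrm{Den}\big(\eta(p)^rp^{-r-2s},T\big)$$
satisfies $d_p(T,0)=d_p(T)$ for every $r$.

**Theorem A.** *Let $p$ be unramified in $F$.*

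1. *We have*
$$\mathrm{Int}_{p,\rm global}(T)=\mathrm{Int}_p(T)\cdot\mathrm{vol}^{(p)}(T),$$
*where $\mathrm{Int}_p(T)\in\mathbb Q\log p$ depends only on the isometry classes of $L$ and $T$ over $\mathbb Z_p$. In particular, it does not depend on the signature.*
2. *If $L_p$ is self-dual, then $\mathrm{Int}_p(T)=-\frac12\frac d{ds}\big|_{s=0}d_p(T,s)$.*

**Theorem B.** *Let $m=a$. For every prime $p$, ramified or not, we have*
$$\mathrm{Int}_{\mathscr H,p,\rm global}(T)=\mathrm{Int}_{\mathscr H,p}(T)\cdot\mathrm{vol}^{(p)}(T),$$
*with a local factor depending only on $L$ and $T$ over $\mathbb Z_p$. For unramified $p$, the same holds with $\mathscr V$ in place of $\mathscr H$.*

Chen's setting is $b=1$ and $m=a$. (He uses $\mathcal L^-$ instead of $\det\mathcal L^+$. At unramified self-dual primes the two have the same local changes of height, and their ratio is torsion in characteristic $p$.) Other height formulas in signature $(n-1,1)$ include the Kudla–Rapoport conjecture, proved by Li and Zhang [LZ], and Guo's formula for small CM cycles over CM fields [Gu]. The prototype is the formula of Kudla, Rapoport and Yang for Shimura curves [KRY].

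For $b\geq2$, uniformization of the supersingular locus no longer suffices. For example, let $p$ be inert and take signature $(1,2)$. Frobenius maps $A_0$ to $A_0^{(p)}\times A'$ for every $A'$ of signature $(1,1)$. Thus $\mathcal Z(p)$ can have vertical components which are not supersingular and which reach the boundary.

### 1.4. Arithmetic Siegel–Weil

Let $m=a$, and let $\Sigma$ be the set of primes which are ramified or at which $L$ is not self-dual. For $p\in\Sigma$, let $d_p(T,s)$ be $p^{(r+s)\mathrm{val}(T)}$ times the polynomial in $p^{-2s}$ giving the density of $T$ in the sum of $L_p$ and $s$ hyperbolic planes. For positive definite $y$, set
$$E_T^*(y,s)=C\,\Omega(4\pi T^{1/2}yT^{1/2},s)\prod_pd_p(T,s),$$
where $\Omega$ is Shimura's confluent hypergeometric function (8.1). Up to a factor independent of $T$ and $y$, this is the $T$-th Fourier coefficient of the weight $n$ Siegel Eisenstein series on $U(m,m)$ attached to $L$. The Siegel–Weil point is $s=0$. The term $\mathrm{Int}_{\infty,\rm global}(T,y)$ below is the contribution of the Green current (Section 8).

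**Theorem C.** *Let $m=a$. Modulo $\sum_{p\in\Sigma}\mathbb Q\log p$, we have*
$$\mathrm{Int}_{\infty,\rm global}(T,y)+\sum_{p\notin\Sigma}\mathrm{Int}_{p,\rm global}(T)\equiv-\frac12\,\frac d{ds}\Big|_{s=0}E_T^*(y,s).$$

This falls short of the full arithmetic Siegel–Weil conjecture in three ways. We do not treat vertical cycles at ramified primes, which [Ch] does for exotic smooth models with $b=1$. We compute the Archimedean term only for $m=a$. We always take $T$ positive definite.

### 1.5. Outline

Part 1 sets up virtual classes and the mass formula.

Part 2 contains the main argument, for inert $p$. We view $\mathcal D(T)$ as a space of homomorphisms out of a display whose Hodge filtration is too large by one line. We then enlarge the display repeatedly. This is a version in families of Laffaille's algorithm [Laf], and is analogous to partial Frobenius for shtukas. Each step leaves a residual term. The residual terms are governed by cycles on a Rapoport–Zink space without polarization, and these cycles do not depend on $L$. We never compute them. A rank argument shows that they act as a single multiplier after Hironaka's spherical transform, and one elementary case determines the multiplier. The function field theory of Feng, Yun and Zhang [FYZ] guided this approach but is not used in the proofs.

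Part 3 deduces the theorems.

# Part 1. Global special cycles

## 2. Virtual classes and volumes

### 2.1. Virtual classes

Let $\mathcal B$ be an equidimensional projective scheme over a field or a discrete valuation ring, and let $\mathcal E$ be a vector bundle on it. Let $Z\to\mathcal B$ be a disjoint union of closed immersions. We say that $Z$ is *cut out by* $\mathcal E$ if each piece, with ideal $I$, admits a surjection $\mathcal E^\vee\to I/I^2$. We then set
$$[Z]^{\rm vir}=\{c(\mathcal E)\cap s(Z,\mathcal B)\}_{\dim\mathcal B-\operatorname{rk}\mathcal E}.$$

By Jouanolou's trick, there is an affine bundle over $\mathcal B$ with affine total space, and pulling back to it does not change Chow groups. There each surjection lifts to a section of $\mathcal E$, whose zero scheme contains the given piece as an open and closed subscheme. So $[Z]^{\rm vir}$ becomes a localized top Chern class [Fu, §14.1]. It is therefore compatible with proper pushforward, specialization and iterated zero loci, and it satisfies the excess formula.

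**Lemma 2.1.** *Let $\alpha\colon\mathcal E'\to\mathcal E$ be an injection of bundles whose cokernel is a bundle $\mathcal K$ of rank $u$ on an effective Cartier divisor $\Delta$. Suppose $s$ is a section of $\mathcal E'$ over $V(I^2)$ such that the coordinates of $\alpha(s)$ generate $I/I^2$. Let $Z'\subseteq Z$ be the zero scheme of $s$, which is cut out by $\mathcal E'$. Let $Z''=Z\cap\Delta$, which is cut out in $\Delta$ by $\ker(\mathcal E|_\Delta\to\mathcal K)$. Then*
$$[Z]^{\rm vir}=[Z']^{\rm vir}+c_{u-1}\big(\mathcal K-\mathcal O(\Delta)\big)\cap[Z'']^{\rm vir}.$$

*Proof.* As above, we may assume that $s$ is a global section and that $Z$ is the zero scheme of $\alpha(s)$. All three classes are Gysin pullbacks along $s$ from the total space of $\mathcal E'$. So we may take $s$ to be the tautological section on that total space.

Locally $\alpha(s)=(s'',\delta s')$, where $\delta$ defines $\Delta$. Away from the zero section $Z'$, the scheme $Z$ equals $Z''$ and is regularly embedded, with excess bundle of class $\mathcal K-\mathcal O(\Delta)$. Hence the two sides differ by a top-dimensional cycle on $Z'$. This cycle vanishes away from $\Delta$, so it is zero. ∎

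### 2.2. Special cycles

Models exist for small $K$. Apply the toroidal compactification of [FC, Chapter IV] to $(A\times A^\vee)^4$, normalize, and use Chow's lemma; endomorphisms extend by [FC, I.2.7]. Some multiple $c_0\lambda$ of the polarization comes from a relatively ample cubical line bundle $\mathscr A$ on $G$. Any two models are dominated by a third. By the projection formula our numbers are independent of the model, and shrinking $K$ multiplies them by the index. We shrink $K$ freely and divide by this index.

Let $(B,\lambda_B)$ be a quasi-polarized abelian scheme with $\mathcal O_F$-action, of dimension $m$, over a base $S$. Let $\mathcal Z(B)\to S\times\mathcal M$ parameterize $\mathcal O_F$-linear homomorphisms $x\colon B\to G$ such that $x^*\mathscr A$ induces $c_0\lambda_B$. Such an $x$ has finite kernel.

**Lemma 2.2.** *The morphism $\mathcal Z(B)\to S\times\mathcal M$ is finite and unramified. Suppose that $\ell$ is invertible on $S$, that $A_0[\ell^\infty]$ and $B[\ell^\infty]$ are constant, and that $\lambda_B$ has constant degree. Then the morphism is a disjoint union of closed immersions once $K_\ell$ is small enough.*

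*Proof.* The graphs have a fixed Hilbert polynomial, so the morphism is of finite type. It is unramified by rigidity, and proper by [FC, I.2.7].

The second part adapts an argument in [Ch]. For small $K_\ell$, the separated étale group $G[\ell^e]$ is generically constant, so it embeds in a constant group. Thus $x|_{B[\ell^e]}$ is locally constant. It suffices to show that this restriction determines $x$ at geometric points. Suppose $x-x'=\ell^ez$, and let $\lambda_z$ be induced by $z^*\mathscr A$. The parallelogram law gives
$$0\le\operatorname{tr}\big((c_0\lambda_B)^{-1}\lambda_z\big)\le8m\ell^{-2e}.$$
The denominator of this trace is bounded in terms of $\deg(c_0\lambda_B)$. For large $e$ it follows that $\lambda_z=0$, hence $z=0$. ∎

For a positive definite lattice $N$ of rank $m$, put $\mathcal Z(N)=\mathcal Z(A_0\otimes_{\mathcal O_F}N)$. This is $\mathcal Z(T)$ when $N=\mathcal O_F^m$ has Gram matrix $T$, and we use $\mathcal D(N)$, $\mathrm{vol}(N)$, etc. accordingly. The obstruction to lifting a homomorphism $A_0\to G$ across a square-zero ideal $\mathfrak a$ lies in $H^1(A_0,\mathcal O)\otimes\mathfrak a\,\mathrm{Lie}\,G$. By $\mathcal O_F$-linearity it lies in the $\mathcal L^-$ summand. So $\mathcal Z(N)$ is cut out by $(\mathcal L^-)^m$ over $\breve{\mathbb Z}_p$.

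### 2.3. Mass formula

Put $\omega_0=c_{a-m}(\mathcal L^+)\theta$ and $\omega_1=c_{b-1}(\mathcal L^-)\theta$. Their degrees are $e_j=(a-m+j)(b-j)$. Note that $e_1-e_0\equiv r-1\pmod 2$.

For a Hermitian lattice $N$ of rank $m$ with Gram matrix $T_N$, consider the variety of isometric embeddings $N_{\mathbb Q}\to V$. It carries the gauge form $\det(T_N)^{-r}\,dx/dT$, which is independent of the choice of basis. By definition, $d_\ell(N)$ is the measure of the set of embeddings taking $N_\ell$ into $L_\ell$.

**Proposition 2.3.** *There is a constant $C=C(L,K,m)$ with the following property. Let $j\in\{0,1\}$, let $B/\mathbb C$ have signature $(m-j,j)$, and put $N=\mathrm{Hom}_{\mathcal O_F}(H_1A_0,H_1B)$.*

1. *The scheme $\mathcal Z(B)|_{\rm Sh}$ is smooth of dimension $e_j$. The degree of $\omega_j$ on its closure is $(-1)^{e_j}C\prod_\ell d_\ell(N)$.*
2. *Suppose the components are weighted by a function of the $U(L_p)$-orbit of the embedding $N_p\to L_p$. Then (1) holds with $d_p(N)$ replaced by the integral of that function.*
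3. *The class $\omega_j$ has degree zero on cycles in the boundary of $\mathcal Z(B)$.*

*Proof.* Fix an embedding $N_{\mathbb Q}\to V$, and let $H$ be the unitary group of the orthogonal complement. By Witt's theorem,
$$\mathcal Z(B)|_{\rm Sh}=H(\mathbb Q)\backslash\,\mathbb D_H\times\{g\in U(V)(\mathbb A_f)/K:N\subseteq g\hat L\}.$$
The compact dual of the symmetric domain $\mathbb D_H$ is the Grassmannian of $(b-j)$-planes in $\mathbb C^r$. Up to trivial summands, $\mathcal L^-$ and $\mathcal L^+$ correspond to the dual of the tautological subbundle and to the quotient bundle. So $\omega_j$ corresponds to the class of a point.

By Hirzebruch–Mumford proportionality [Mu], the degree in (1) is $(-1)^{e_j}$ times the volume of $H(\mathbb Q)\backslash H(\mathbb R)\times\{g\}$. Here the measure gives the compact form of $H(\mathbb R)$ volume $1$. Divide a fixed gauge form on $U(V)$ by the gauge form above, obtaining one on $H$. The volume it gives to the compact form is independent of $N$, because all these data become isomorphic over $\mathbb C$. The Tamagawa number of $H$ is $2$. Weil's unfolding now gives (1) and (2). (For $r=1$ the product converges conditionally.)

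For (3), pass to a finite normal cover of a boundary subvariety. Then $G$ contains a nontrivial split torus stable under $\mathcal O_F$ [FC, I.2.9]. Its Lie algebra and $\mathrm{Lie}\,B$ give trivial subbundles of ranks at least $m-j+1$ in $\mathcal L^+$ and $j+1$ in $\mathcal L^-$. So $c_{a-m}(\mathcal L^+)$ vanishes if $j=0$, and $c_{b-1}(\mathcal L^-)$ vanishes if $j=1$. ∎

# Part 2. Inert primes

In Part 2 the prime $p$ is inert. Put $X_0=A_0[p^\infty]$, and let $\mathbb W=F_p^m$ with the form $T$. We identify a lattice $N\subset\mathbb W$ with the global lattice which agrees with $\mathcal O_F^m$ away from $p$. We write $\mathbf 1$ for the characteristic function of the integral Hermitian lattices. Superscripts $\pm$ denote eigenspaces for $\mathcal O_F$, and all maps are $\mathcal O_F$-linear.

## 3. Weak displays

### 3.1. Terminology

Let $R$ be a $p$-adically complete Noetherian $\breve{\mathbb Z}_p$-algebra. Write $\sigma$ for the Frobenius of $W(R)$, and put $I_R=\mathbf VW(R)$. Let $P$ be a finite projective $W(R)$-module with $\mathcal O_F$-action. Let $\mathcal F$ be a stable direct summand of $\bar P=P/I_RP$, with preimage $Q\subseteq P$. Choose $P=P'\oplus P''$ with $Q=P'\oplus I_RP''$, and set
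$$\widetilde P=\sigma^*P'\oplus\sigma^*P'',\qquad \nu\colon Q\to\widetilde P,\quad\nu\big(v'+\mathbf V(\xi)v''\big)=1\otimes v'+\xi\otimes v''.$$
A filtered map $g$ induces a unique linear map $\widetilde g$ with $\widetilde g\nu=\nu g$. In particular, $\widetilde P$ does not depend on the splitting. Enlarging $\mathcal F$ to $\bar P$ gives a map $\widetilde P\to\sigma^*P$, which is $1$ on $\sigma^*P'$ and $p$ on $\sigma^*P''$. Note that $(\widetilde P)^\pm=\widetilde{P^\mp}$.

Let $\hat G$ be a commutative formal Lie group, with Cartier module $\mathsf C$. If $g\colon P\to\mathsf C$ is linear and $g(Q)\subseteq\mathbf V\mathsf C$, define $\widetilde g\colon\widetilde P\to\mathsf C$ by $\widetilde g\nu=\mathbf V^{-1}g$. If $h\colon P\times P\to W(R)$ is bilinear and $h(Q,Q)\subseteq I_R$, define $\widetilde h$ by $\widetilde h(\nu v,\nu w)=\mathbf V^{-1}h(v,w)$.

**Definition 3.1.** A *weak display* is a triple $\mathcal Y=(P,\mathcal F,\psi)$, where $\psi\colon P\to\widetilde P$ is linear and the composite $\mathbf V^\sharp\colon P\to\widetilde P\to\sigma^*P$ is nilpotent modulo $(p,I_R)$.

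- A *homomorphism* $\mathcal Y\to\hat G$ is a map $g$ as above with $\widetilde g\psi=g$.
- A *form* on $\mathcal Y$ is an alternating $h$ as above, with $P^\pm$ isotropic and $\widetilde h\circ(\psi\times\psi)=h$.

If $\psi$ is bijective, this is a nilpotent display, with divided Frobenius $\psi^{-1}\nu$. It then corresponds to a formal $p$-divisible group $Y$ with Hodge filtration $\mathcal F$ [Zi, Lau]. Our homomorphisms are the homomorphisms $Y\to\hat G$, by Zink's presentation of the Cartier module [Zi, Proposition 90]. For supersingular $Y$, our forms are the antisymmetric $\mathcal O_F$-compatible homomorphisms $Y\to Y^\vee$, by the duality theory of [Zi].

### 3.2. Deformations

Suppose $p$ is nilpotent in $R$, and let $\mathfrak a$ be an ideal of square zero. The kernel of reduction on $\mathsf C$ is
$$\mathsf C_{\mathfrak a}=\prod_{i\geq0}\mathbf V^i(\mathfrak a\,\mathrm{Lie}\,\hat G).$$
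The factor with $i=0$ is a $W(R)$-submodule. Extend $\mathbf V^{-1}$ by zero on it, obtaining a $\sigma$-linear map on $\mathbf V\mathsf C+\mathsf C_{\mathfrak a}$. Then $\widetilde g$ is defined whenever $g$ is a linear lift of a homomorphism over $R/\mathfrak a$. The same applies to forms, with $\mathsf C=W(R)$.

**Lemma 3.2.** *A homomorphism over $R/\mathfrak a$ has a unique linear lift $g$ with $\widetilde g\psi=g$. It lifts to a homomorphism if and only if $\bar g\colon\mathcal F\to\mathfrak a\,\mathrm{Lie}\,\hat G$ vanishes. The same holds for forms, with obstruction $\bar h\colon\mathcal F^+\otimes\mathcal F^-\to\mathfrak a$.*

*Proof.* This is Zink's argument, which does not need $\psi$ to be invertible. Linear lifts form a torsor under $\mathrm{Hom}(P,\mathsf C_{\mathfrak a})$. On this group, the $i$-th iterate of $g\mapsto\widetilde g\psi$ is the linearization of $\mathbf V^{-i}g$ composed with $(\mathbf V^\sharp)^i$. A power of $(p,I_R)$ kills $\mathsf C_{\mathfrak a}$, so this operator is nilpotent. Hence there is a unique fixed lift. It is a homomorphism exactly when $g(Q)\subseteq\mathbf V\mathsf C$. For forms, apply $\mathbf V^\sharp$ in both variables. ∎

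A homomorphism from a supersingular abelian scheme to $G$ lifts if and only if its formal completion does, by Drinfeld's argument [Ka2, Lemma 1.1.3]. We apply Lemma 3.2 on first infinitesimal neighborhoods. It shows that the spaces of homomorphisms below are cut out by $\mathcal Hom_{\mathcal O_F}(\mathcal F,\mathrm{Lie}\,G)$, and the spaces of forms by $(\mathcal F^+\otimes\mathcal F^-)^\vee$.

## 4. A Rapoport–Zink space

Let $\mathcal N$ parameterize $p$-divisible groups $Y$ with $\mathcal O_F$-action of signature $(m-1,1)$, together with a quasi-isogeny from $X_0^m$ modulo $p$. No polarization is imposed. This formal scheme is formally smooth of relative dimension $2m-2$ over $\breve{\mathbb Z}_p$, and the irreducible components of $\mathcal N_{\rm red}$ are projective [RZ]. The group $\mathrm{GL}(\mathbb W)$ acts on it.

Modifying $A_0^m$ at $p$ gives an abelian scheme $A_Y$ over $\mathcal N$, with a quasi-polarization $\lambda_T$. Let $\mathcal U^c\subseteq\mathcal N$ be the locus where $p^c\lambda_T$ is a homomorphism on $Y$. Put
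$$\mathcal C=\mathcal Z(A_Y)\to\mathcal N\times\mathcal M.$$
It lies over $\mathcal U^c$ for $c=v_p(c_0)$. We write $\mathcal U$ for any $\mathcal U^c$.

### 4.1. Dimensions

The next lemma is a lattice argument in the style of Vollaard. The components it describes were studied by Helm, Tian and Xiao [HTX].

**Lemma 4.1.** *The scheme $\mathcal N_{\rm red}$ has dimension $m-1$. Its components of that dimension are indexed $\mathrm{GL}(\mathbb W)$-equivariantly as $S_{\Lambda,j}$, for lattices $\Lambda\subset\mathbb W$ and $0\le j<m$. At the geometric generic point of $S_{\Lambda,j}$ we have $\mathrm{Hom}_{\mathcal O_F}(X_0,Y)=\Lambda$.*

*Proof.* Let $P$ be the Dieudonné module of a point over an algebraically closed field $\kappa$. Put $\tau=\mathbf V^{-1}\mathbf F$, $M=P^+$ and $M'=\mathbf V^{-1}P^-$. Points correspond to pairs of lattices in $\mathbb W\otimes W(\kappa)$ such that $M$ and $\tau M$ both have colength one in $M'$.

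If $\tau M\neq M$, then $M'=M+\tau M$, and $(M\cap\tau^{-1}M,M)$ is another such pair. Repeating this step, we reach the largest $\tau$-stable sublattice $\Lambda_\kappa=\Lambda\otimes W(\kappa)$ of $M$. Going back up gives
$$M=\Lambda_\kappa+\langle v,\dots,\tau^{j-1}v\rangle,\qquad M'=M+\langle\tau^jv\rangle,$$
with $v,\dots,\tau^jv$ independent in $p^{-1}\Lambda_\kappa/\Lambda_\kappa$. The triple $(\Lambda,j,[v])$ and the point determine each other. Since $[v]$ ranges over a dense open subset of $\mathbb P^{m-1}$, the lemma follows. ∎

**Lemma 4.2.** *We have $\dim\mathcal U\le m$. The generic fiber of $\mathcal U$ is smooth of dimension $m-1$.*

*Proof.* By Serre–Tate, $\mathcal U$ has the complete local rings of a moduli stack of polarized abelian varieties of signature $(m-1,1)$. This gives the second claim. It remains to show that each point $B$ of that stack over an algebraically closed field $\kappa\supseteq k$ descends to transcendence degree at most $m$. For supersingular $B$, use Lemma 4.1.

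Otherwise, keep the notation $P,M,\tau$. The Hodge slopes of $\tau$ on $M$ are $(-1,0,\dots,0,1)$, and its Newton slopes are not all zero. So the negative Newton slopes sum to $-1$, and the positive ones sum to $1$. The corresponding break points lie on the Hodge polygon. The Newton–Hodge decomposition [Ka1, Theorem 1.6.1] therefore splits $M$, and also $M'=M+\tau M$. We obtain $P=P_<\oplus P_0\oplus P_>$.

The outer parts of $M$ have slopes $\mp1/h$ and rank $h$, and are stable under $\tau^{\mp1}$. Such lattices are unique up to powers of $\tau$. The middle part is the Dieudonné module of some $X_0\otimes N_0$. Hence all lattices of signature $(m-1,1)$ in the isocrystal descend to any algebraically closed field over which one of them is defined. We may therefore replace $B$ by an isogenous variety of the same signature.

Replace $P_>$ by the dual of $P_<$, and $N_0$ by an integral lattice with $\mathrm{val}(N_0)\le1$. The pairing $\bar P^+\times\bar P^-\to\kappa$ now has corank at most one. The tangent space at $B$ consists of the first order deformations of $(\mathcal F^+,\mathcal F^-)$ which remain orthogonal. The map $\bar P^+/\mathcal F^+\to(\mathcal F^-)^\vee$ has rank at least $m-2$. So the tangent space has dimension at most $(2m-2)-(m-2)=m$. ∎

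### 4.2. Intersection numbers

We write $F_d$ for the filtration of $K_0'$ by dimension of support.

**Lemma 4.3.** *Let $S\to\mathcal N$ be a morphism from a projective $k$-scheme of dimension $d$. Let $\mathcal G$ be a coherent sheaf, with support of dimension at most $e$, on a formal scheme $\mathcal X$ projective over $\mathcal N$. Then $\mathcal O_S\otimes^{\mathbb L}_{\mathcal N}\mathcal G$ lies in $F_{d+e-(2m-1)}K'_0(\mathcal X_S)_{\mathbb Q}$.*

*Proof.* By dévissage, $\mathcal G$ is either killed by $p$ or $p$-torsion free. So the class of $\mathcal G\otimes^{\mathbb L}k$ is zero or is that of a sheaf of dimension at most $e-1$. Tensor this sheaf with $\mathcal O_S$ over $k$. We must pull the result back along the graph $S\to S\times\mathcal N_k$, a regular immersion of codimension $2m-2$.

The pullback can be computed from the associated graded sheaf on the normal bundle. That bundle is a scheme over $\mathcal X_S$, and the sheaf has dimension at most $d+e-1$. Restriction to the zero section lowers the filtration by $2m-2$. ∎

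Let $\Gamma$ be a class in $K_0'(\mathcal U)_{\mathbb Q}$, given separately on each part of $\mathcal N$ of fixed height. Set
$$\langle S,\Gamma\rangle=\chi\big(\mathcal O_S\otimes^{\mathbb L}_{\mathcal N}\Gamma\big).$$
By Lemmas 4.2 and 4.3, this vanishes when $\dim S<m-1$. For $\dim S=m-1$, it therefore depends only on the image of the cycle $[S]$ in $\mathcal N_{\rm red}$.

A point $z$ of the generic fiber of $\mathcal U$ gives a Hermitian lattice $N_z=\mathrm{Hom}_{\mathcal O_F}(T_pX_0,T_pY_z)$. Call a function on Hermitian lattices *bounded* if, for some $c$, it vanishes unless $p^c(N,N)\subseteq\mathcal O_{F_p}$.

**Definition 4.4.** A pair $(f,\Gamma)$ is *compatible* if $f$ is a bounded function of isometry classes of rank $m$ lattices, $\Gamma$ is a class on $\mathcal U^c$ for the same $c$, and $\Gamma$ has rank $f(N_z)$ at every $z$.

Our main example will be
$$f_L(N)=(-1)^{(r-1)(\mathrm{val}(N)-\mathrm{val}(T))}\,d_p(N)\,\mathrm{vol}^{(p)}(T). \tag{4.1}$$
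For $N\subset\mathbb W$ we have $f_L(N)=\mathrm{vol}(N)$.

**Proposition 4.5.** *Let $\omega$ be a homogeneous polynomial in the Chern classes of $\mathcal L^\pm$. There is a class $\Gamma_\omega$ such that*
$$\deg\big(\omega\cap[\mathcal C_S]^{\rm vir}\big)=\langle S,\Gamma_\omega\rangle$$
*for every equidimensional projective $k$-scheme $S\to\mathcal N$ for which $\mathcal C_S$ has virtual dimension $\deg\omega$. The pair $(f_L,\Gamma_{\omega_1})$ is compatible.*

*Likewise, there is a compatible pair $(\mathbf 1,\Gamma^0)$ with $\deg[\mathcal U^0_S]^{\rm vir}=\langle S,\Gamma^0\rangle$ when $\dim S=m-1$.*

*Proof.* Work at one height, so that Lemma 2.2 applies, and with one piece of $\mathcal C$ at a time. Let $\mathcal E$ be the bundle cutting out $\mathcal C$. Blow up $\mathcal C\times\{0\}$ in $\mathcal B=\mathcal N\times\mathcal M\times\mathbb P^1$, obtaining $\mathcal B'$ with exceptional divisor $D$. Put $\mathcal Q=(\mathcal E\oplus\mathcal O)|_D/\mathcal O_D(D)$. Choose $\gamma\in K_0(\mathcal M)_{\mathbb Q}$ whose Chern character has leading term $\omega$. Define $\Gamma_\omega$ to be the pushforward of $\lambda_{-1}(\mathcal Q^\vee)\cdot\gamma$ from $D$ to $\mathcal U$.

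By Lemma 4.3, the class $\mathcal O_S\otimes^{\mathbb L}\mathcal O_{\mathcal B'}$ has a leading cycle $\zeta$ of dimension $\dim\mathcal B_S$. The derived pushforward of $\mathcal O_{\mathcal B'}$ differs from $\mathcal O_{\mathcal B}$ by sheaves of smaller dimension. So the same lemma shows that $\zeta$ pushes forward to $[\mathcal B_S]$. By the excess formula, $[\mathcal C_S]^{\rm vir}$ is the pushforward of $c_{\rm top}(\mathcal Q)\cap(D\cdot\zeta)$. Riemann–Roch and the projection formula give the displayed identity.

To find the rank of $\Gamma_{\omega_1}$, algebraize over a complete local ring of $\mathcal N$. Localize at the generic point of a horizontal component of $\mathcal U$. The rank is then the degree of $\omega_1\cap[\mathcal C]^{\rm vir}$ over the residue field, which we embed in $\mathbb C$. The virtual dimension is
$$(m-1)+ab-\big((m-1)b+a\big)=e_1.$$
By Proposition 2.3(1), the virtual class is the fundamental class over $\mathrm{Sh}$. By Proposition 2.3(3), the boundary contributes nothing. The lattice attached to $A_Y$ is $N_z$ at $p$, and has Gram matrix $T$ elsewhere. It has signature $(m-1,1)$, so the product formula gives $\mathrm{val}(N_z)\not\equiv\mathrm{val}(T)\pmod2$. Hence the rank is $(-1)^{e_1-e_0}d_p(N_z)\mathrm{vol}^{(p)}(T)=f_L(N_z)$.

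For the last assertion, replace $(\mathcal M,\mathcal C,\omega)$ by $(\mathrm{Spec}\,\breve{\mathbb Z}_p,\mathcal U^0,1)$. ∎

## 5. Saturation

### 5.1. A tower of weak displays

Fix a lattice $N\subset\mathbb W$. Let $P_0$ be the display of $X_0\otimes N$. Its Hodge filtration is $\bar P_0^-$. Let $\mathbb P_0=\mathbb P^{m-1}_{\breve{\mathbb Z}_p}$ be the space of lines $\ell_0\subseteq\bar P_0^+$. Enlarge the filtration to $\mathcal F_0=\ell_0\oplus\bar P_0^-$, and compose the structure map of the display with $\widetilde{\rm id}$. This gives a weak display $\mathcal Y_0$ over the $p$-adic completion of $\mathbb P_0$.

We construct blow-ups $\mathbb P_j$ and weak displays $\mathcal Y_j=(P_j,\mathcal F_j,\psi_j)$, where $\mathcal F_j=\ell_j\oplus\bar P_j^-$ for a line $\ell_j\subseteq\bar P_j^+$. They will satisfy the following condition, which holds for $j=0$.

$(*)$ The map $\psi_j$ is bijective on one eigenspace. On the other, its determinant is $p$ times a unit. The latter eigenspace is $-$ for even $j$ and $+$ for odd $j$.

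Given $\mathcal Y_{j-1}$, put $P_j=\widetilde P_{j-1}$. The zero scheme of $\bar\psi_{j-1}|_{\ell_{j-1}}$ lies in the special fiber, and is empty for odd $j$. Let $\mathbb P_j$ be its blow-up. Let $\ell_j$ be the saturation of the image of $\ell_{j-1}$, which is now a subbundle. Then $\psi_{j-1}\colon P_{j-1}\to P_j$ is filtered, and we put $\psi_j=\widetilde{\psi_{j-1}}$.

The maps $\widetilde P\to\sigma^*P$ intertwine $\psi_j$ with $\sigma^*\psi_{j-1}$. The filtrations have the same ranks and the Witt rings are $p$-torsion free, so $(*)$ follows. At a geometric point of the special fiber, $P_j$ contains $P_0$ with colength $j$. There $\mathbf V^\sharp$ is the Verschiebung of an isocrystal of slope $1/2$, which gives nilpotence.

Let $\Delta_j\subset\mathbb P_j$ be the special fiber for odd $j$, and the exceptional divisor for even $j$. In both cases it is a Cartier divisor and a projective $k$-scheme. By $(*)$, the cokernel of $\mathcal F_j^\vee\to\mathcal F_{j-1}^\vee$ is a line bundle $\mathcal K_j$ on $\Delta_j$. Over $\Delta_j$, the image of $\mathcal F_{j-1}$ is a subbundle $\mathcal F_j''\subset\mathcal F_j$ of corank one.

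**Lemma 5.1.** *Over $\Delta_j$, the triple $(P_j,\mathcal F_j'',\widetilde{\psi_{j-1}})$ is the display of a $p$-divisible group $Y_j$, with an isogeny $X_0\otimes N\to Y_j$ of height $j$. The signature of $Y_j$ is $(m-1,1)$ for odd $j$ and $(m,0)$ for even $j$.*

*Proof.* The map $\psi_j$ is this structure map followed by the map induced by $\mathcal F_j''\subset\mathcal F_j$. At geometric points, both $\psi_j$ and the latter map have determinant of valuation one. So the structure map is bijective. The signature is read off from $\mathcal F_j''$. ∎

For odd $j$ we obtain a morphism $\Delta_j\to\mathcal N$. Let $\mathsf S(N)$ be the sum, over odd $j$, of the images of the cycles $[\Delta_j]$. It is a combination of the $S_{\Lambda,i}$ with $\Lambda\supseteq N$.

For even $j$, the group $Y_j$ is locally constant, of the form $X_0\otimes N'$ with $N'\supset N$. Let $\Delta_{N'}\subseteq\Delta_j$ be the corresponding open and closed subscheme. Define
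$$\beta_{j,i}=\sum_{s+t=i}c_1(\mathcal K_j)^s\,c_1(\mathcal K_j(-\Delta_j))^t,\qquad\mathsf n(N,N')=\deg\big(\beta_{j,m-1}\cap[\Delta_{N'}]\big).$$
Both $\mathsf S$ and $\mathsf n$ are $\mathrm{GL}(\mathbb W)$-equivariant. They involve neither $T$ nor $\mathcal M$. For a compatible pair, put
$$\Psi_{f,\Gamma}(N)=\sum_{N'}\mathsf n(N,N')f(N')+\langle\mathsf S(N),\Gamma\rangle.$$
Only finitely many terms are nonzero.

### 5.2. Residual terms

**Proposition 5.2.** *For every lattice $N\subset\mathbb W$,*
$$\deg\big(\theta\cap[\mathcal D(N)]^{\rm vir}\big)=\Psi_{f_L,\Gamma_{\omega_1}}(N),\qquad \mathrm{val}(N)\,\mathbf 1(N)=\Psi_{\mathbf 1,\Gamma^0}(N).$$

*Proof.* Let $Z_j\to\mathbb P_j\times\mathcal M$ parameterize points $x\in\mathcal Z(N)$ together with a homomorphism $\mathcal Y_j\to\hat G$ restricting to $\hat x$ on $P_0$. Here $p$ is nilpotent on test rings. Then $Z_0=\mathcal D(N)$. Put $\mathcal E_j=\mathcal Hom_{\mathcal O_F}(\mathcal F_j,\mathrm{Lie}\,G)$. We pull $Z_{j-1}$ back to $\mathbb P_j$, which does not change virtual degrees.

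Suppose $g'$ is a homomorphism on $\mathcal Y_j$, with restriction $g=g'\psi_{j-1}$. Then $g'=\widetilde{g'}\psi_j=\widetilde g$. Conversely, given a homomorphism $g$ on $\mathcal Y_{j-1}$, the map $g'=\widetilde g$ restricts to $g$. The same equality shows that $g'$ is a homomorphism as soon as $\bar g'$ kills $\mathcal F_j$. So $Z_j$ is the zero scheme in $Z_{j-1}$ of the section $s=\bar g'|_{\mathcal F_j}$ of $\mathcal E_j$.

Over $\Delta_j$, the map $\bar g'$ kills $\mathcal F_j''$ automatically. The same argument identifies $Z_{j-1}|_{\Delta_j}$ with the locus where $\hat x$ factors through $Y_j$. This locus is $\mathcal C_{\Delta_j}$ for odd $j$, and $\coprod_{N'}\Delta_{N'}\times\mathcal Z(N')_k$ for even $j$.

The canonical lift of $g$ from Lemma 3.2 extends $s$ to the first infinitesimal neighborhood of $Z_{j-1}$. Since $\widetilde g\psi_{j-1}=g$, the image of $s$ in $\mathcal E_{j-1}$ is the obstruction. So Lemma 2.1 applies to $\mathcal E_j\to\mathcal E_{j-1}$. The cokernel is $\mathcal K_j\otimes\mathcal V$, where $\mathcal V=\mathcal L^-$ for odd $j$ and $\mathcal V=\mathcal L^+$ for even $j$. For $\mathcal V$ of any rank $u$,
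$$c_{u-1}\big(\mathcal K_j\otimes\mathcal V-\mathcal O(\Delta_j)\big)=\sum_{i=0}^{u-1}c_{u-1-i}(\mathcal V)\,\beta_{j,i}. \tag{5.1}$$
Cap with $\theta$ and take degrees.

- For even $j$, only $i=\dim\Delta_j=m-1$ contributes. By specialization, the contribution is $\sum_{N'}\mathsf n(N,N')\mathrm{vol}(N')$.
- For odd $j$ and $i>0$, the cycle $\beta_{j,i}\cap[\Delta_j]$ has dimension less than $m-1$. It contributes nothing, by Proposition 4.5. The term $i=0$ gives $\langle\Delta_j,\Gamma_{\omega_1}\rangle$.

The process terminates. At a geometric point of $Z_j$, the module $P_j/P_0$ of length $j$ embeds in the torsion of $\mathsf C/\hat x(P_0)$, which has finite length. So the images of the $Z_j$ in $\mathcal Z(N)$ are decreasing closed sets with empty intersection. Hence $Z_j$ is empty for large $j$. Summing over $j$ proves the first formula.

In the second formula, both sides vanish unless $N$ is integral. For integral $N$, repeat the argument with $Z_j\subseteq\mathbb P_j$ the locus where the form on $P_0$ defined by $T$ extends to a form on $\mathcal Y_j$. Now $\mathcal E_j=(\ell_j\otimes\bar P_j^-)^\vee$. The scheme $Z_0$ is the zero locus of the Gram matrix of $N$, viewed as a map $\mathcal O(-1)\to\mathcal O^m$. Its virtual degree is $\mathrm{val}(N)$. Also $Z_j$ is empty for $j>\mathrm{val}(N)$.

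For odd $j$, the bundle $\mathcal V$ has rank one, and the residual term is $[\mathcal U^0_{\Delta_j}]^{\rm vir}$. For even $j$, the bundle $\mathcal V=(\bar P_j^-)^\vee$ is trivial of rank $m$ on $\Delta_j$. So (5.1) reduces to $\beta_{j,m-1}$, and the residual term is $\sum_{N'}\mathsf n(N,N')\mathbf 1(N')$. ∎

## 6. Constant terms

### 6.1. Lattices

For an ordered basis $e=(e_1,\dots,e_m)$, let $\mathrm{Lat}(e)$ be the orbit of the lattice $\langle e\rangle$ under the upper unipotent group. For $t\in\mathbb Z^m$, write $p^te=(p^{t_i}e_i)_i$. Each lattice lies in $\mathrm{Lat}(p^te)$ for exactly one $t$.

Let $\mathsf R$ be the ring obtained from $\mathbb Q[[x_1/x_2,\dots,x_{m-1}/x_m,x_m]]$ by inverting monomials. It is a domain. Let $\mathsf R_0$ be the subring of series with even exponents. Then $\mathsf R$ and its fraction field are graded by $(\mathbb Z/2)^m$. We write $(\cdot)_d$ for the component of degree $d$ modulo $2$.

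Let $e$ be an orthogonal basis with $v_p(e_i,e_i)=d_i$, and let $g$ be a bounded function on lattices. Set
$$\mathrm{CT}_e(g)=\sum_{t\in\mathbb Z^m}x^{d+2t}\sum_{N\in\mathrm{Lat}(p^te)}g(N)\ \in\ x^d\,\mathsf R_0.$$
The inner sums are finite by Gram–Schmidt. The series lies in $\mathsf R$ because the valuations of the leading principal minors are bounded below.

If $f$ is a function of isometry classes, let $\mathrm{CT}(f)\in\mathsf R$ be the series with components $\mathrm{CT}(f)_d=\mathrm{CT}_e(f)$, for all $d$. This is a form of Hironaka's spherical transform [Hi].

**Lemma 6.1.** *A bounded function $g$ on lattices in $\mathbb W$ is determined by the series $\mathrm{CT}_e(g)$, as $e$ runs over orthogonal bases.*

*Proof.* Every lattice $N$ has an orthogonal basis $e$ with $d_1\le\dots\le d_m$. We claim that any other $N'\in\mathrm{Lat}(e)$ has lexicographically smaller invariants $d'$. Since $e_1\in N'$, we have $d_1'\le d_1$. If equality holds, then $e_1$ splits off orthogonally from $N'$, and we continue with $e_2$. This proves the claim. The sum of $g$ over $\mathrm{Lat}(e)$ thus determines $g(N)$ by induction. ∎

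### 6.2. Cycles

By a *family* we mean a rule which assigns to each ordered basis $e$ of $\mathbb W$ a cycle
$$Z(e)=\sum_{j=0}^{m-1}\sum_tc_{j,t}\sum_{\Lambda\in\mathrm{Lat}(p^{-t}e)}S_{\Lambda,j},\qquad\text{where }c_j=\sum_tc_{j,t}x^{2t}\in\mathsf R_0.$$
Families form a free $\mathsf R_0$-module of rank $m$. They do not involve the Hermitian form.

Fix a compatible pair $(f,\Gamma)$. The functions $g_j(\Lambda)=\langle S_{\Lambda,j},\Gamma\rangle$ are bounded, since $X_0\otimes\Lambda$ maps to $Y$ along $S_{\Lambda,j}$. For orthogonal $e$, the series
$$\mathsf G_e(Z):=\sum_t\langle Z(p^te),\Gamma\rangle\,x^{d+2t}=\sum_jc_j\,\mathrm{CT}_e(g_j)$$
is therefore defined, and is $\mathsf R_0$-linear in $Z$. We construct $m$ families for which it can be computed in characteristic $0$.

Let $e$ be any basis, and put $\mathbb W_i=\mathrm{span}(e_1,\dots,e_i)$. Fix $i$, and take lattices
$$N_1\in\mathrm{Lat}(e_1,\dots,e_{i-1})\text{ in }\mathbb W_{i-1},\qquad N_2\in\mathrm{Lat}(e_{i+1},\dots,e_m)\text{ in }\mathbb W/\mathbb W_i.$$
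Let $\mathcal X=\mathcal X(N_1,N_2)\subset\mathcal N$ be the locus where $X_0\otimes\langle e\rangle\to Y$ has height one and both quasi-homomorphisms
$$X_0\otimes N_1\to Y\to X_0\otimes N_2$$
are homomorphisms. By Lemma 3.2, it is locally defined by $m-1$ equations.

**Lemma 6.2.** *The formal scheme $\mathcal X$ is flat over $\breve{\mathbb Z}_p$, and $\mathcal X_k$ is a scheme of pure dimension $m-1$. The sum $\mathrm{Eis}_i(e)=\sum_{N_1,N_2}[\mathcal X(N_1,N_2)_k]$ is a family.*

*Proof.* Consider a $k[[u]]$-point of $\mathcal X_k$. The two homomorphisms show that, in the generic fiber of $Y$, the slope $1/2$ part has height at least $2m-2$. The $\mathcal O_F$-action forces the remaining slopes to be equal, so $Y$ is supersingular. The framing quasi-isogeny then extends over $\mathrm{Spec}\,k[[u]]$, by the isoclinic lifting theorem [OZ, Corollary 3.4]. So the point factors through $\mathcal N_{\rm red}$.

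It follows that $\mathcal X_k$ is a scheme. It has dimension at most $m-1$ by Lemma 4.1. Hence $p$ and the $m-1$ equations form a regular sequence, which proves the first assertion.

If $S_{\Lambda,j}\subseteq\mathcal X$, then $\Lambda$ contains $N_1$ and projects into $N_2$. For given $\Lambda$, this leaves finitely many pairs. If $\Lambda\in\mathrm{Lat}(p^{-t}e)$, it also gives $t_l\geq0$ for $l<i$ and $t_l\le0$ for $l>i$. The height condition bounds $\sum t_l$. So the partial sums of $t$ are bounded below. By equivariance, the multiplicity of $S_{\Lambda,j}$ depends only on $j$ and $t$. ∎

**Lemma 6.3.** *There are nonzero $\epsilon_i\in\mathsf R_0$, depending only on $p$ and $m$, such that*
$$\mathsf G_e(\mathrm{Eis}_i)=\big(\epsilon_i\,x_i\,\mathrm{CT}(f)\big)_d$$
*for every $T$, every compatible pair, and every orthogonal basis $e$.*

*Proof.* Only finitely many components of $\mathcal X_k$ meet $\mathcal U$. Indeed, integrality bounds the partial sums of $t$ from above, and leaves finitely many $\Lambda$ for each $t$. So $\mathcal X\cap\mathcal U$ is proper over $\mathrm{Spf}\,\breve{\mathbb Z}_p$. By flatness, $\langle\mathcal X_k,\Gamma\rangle$ is the Euler characteristic of $\mathcal O_{\mathcal X}\otimes^{\mathbb L}\Gamma$ on the generic fiber.

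The period map $Y\mapsto(\mathcal F^+,\mathcal F^-)$ is étale, and its fibers are isogeny classes [RZ, Chapter 5]. On $\mathcal X$ we have $\mathcal F^+\subseteq\mathbb W_i^+$ and $\mathcal F^-\supseteq\mathbb W_{i-1}^-$. On $\mathcal U$ we have $\mathcal F^-=(\mathcal F^+)^\perp$. Together these conditions define one reduced point, namely $\mathcal F^+=\langle e_i\rangle$. So the generic fibers meet transversally, and each intersection point $z$ contributes $f(N_z)$.

This period point is that of $X_0^{i-1}\times X_0^\sigma\times X_0^{m-i}$. Here $X_0^\sigma$ has the conjugate action and is framed by an isogeny of degree $p$ from $X_0$ over $k$. The associated Hermitian lattice has an orthogonal basis $e'$ with the same valuations as $e$, except that $d_i$ is lowered by one. So the intersection points correspond to those lattices $N'$ which have the volume of $\langle e'\rangle$, contain $N_1$, project into $N_2$, and satisfy $p^c(N',N')\subseteq\mathcal O_{F_p}$.

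For $N'\in\mathrm{Lat}(p^{-t}e')$ with $\sum t_l=0$, the number of admissible pairs $(N_1,N_2)$ depends only on $i$ and $t$. Call it $\epsilon_{i,t}$, so that $\epsilon_{i,0}=1$. The lemma holds with $\epsilon_i=\sum_t\epsilon_{i,t}x^{2t}$. ∎

**Proposition 6.4.** *Put $\mathcal P=\mathrm{CT}(\mathrm{val}\cdot\mathbf 1)/\mathrm{CT}(\mathbf 1)$. For every $T$, every compatible pair, and every orthogonal basis $e$,*
$$\mathrm{CT}_e(\Psi_{f,\Gamma})=\big(\mathcal P\cdot\mathrm{CT}(f)\big)_d.$$

*Proof.* We first show that the families $\mathrm{Eis}_i$ are linearly independent. Suppose $\sum c_i\mathrm{Eis}_i=0$ with $c_i\in\mathsf R_0$. Apply Lemma 6.3 to $(\mathbf 1,\Gamma^0)$ and $T=\mathrm{diag}(p^{d_1},\dots,p^{d_m})$, for every $d\in\{0,1\}^m$. This gives $(\sum c_i\epsilon_ix_i)\,\mathrm{CT}(\mathbf 1)=0$. Since $\mathsf R$ is a domain and the $x_i$ have different degrees, all $c_i$ vanish.

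So the $\mathrm{Eis}_i$ form a basis of the module of families over $\mathrm{Frac}\,\mathsf R_0$. The rule $e\mapsto\sum_{N\in\mathrm{Lat}(e)}\mathsf S(N)$ is a family, because $\mathsf S$ is equivariant and only involves lattices $\Lambda\supseteq N$. Write this family as $\sum c_i\mathrm{Eis}_i$. By Lemma 6.3, the second term of $\Psi_{f,\Gamma}$ has constant term $(\sum c_i\epsilon_ix_i\,\mathrm{CT}(f))_d$.

By equivariance of $\mathsf n$, the first term has constant term $\mathcal P_0\,\mathrm{CT}(f)_d$, where
$$\mathcal P_0=\sum_tx^{2t}\sum_{N\in\mathrm{Lat}(e)}\mathsf n\big(N,\langle p^{-t}e\rangle\big)\in\mathsf R_0.$$
Thus the formula holds with the multiplier $\mathcal P_0+\sum c_i\epsilon_ix_i$, which is independent of $T$, $f$ and $\Gamma$. The second formula of Proposition 5.2, applied for every $d$, shows that this multiplier is $\mathcal P$. ∎

### 6.3. Local densities

Put $q=-1/p$. For a Hermitian matrix $h$, let $\delta_i(h)$ be the valuation of the ratio of its $i$-th and $(i-1)$-th leading principal minors. We use Hironaka's formula for the spherical function at the identity:
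$$\int_{\mathrm{GL}_n(\mathcal O_{F_p})}\prod_iz_i^{\delta_i(\gamma^*\gamma)}\,d\gamma=\mathrm{const}\cdot\prod_{1\le i<j\le n}\frac{1+q^{j-i+1}z_i/z_j}{1+q^{j-i}z_i/z_j}. \tag{6.1}$$
See [Hi]. Her spherical transform is also derived in [CZ], in every residue characteristic.

**Lemma 6.5.** *Put $w_i=(-p)^{m-i}x_i$. Then*
$$\mathrm{CT}\big(\mathrm{Den}(X,\cdot)\big)=\prod_{i<j}\frac{1+qw_i/w_j}{1+w_i/w_j}\,\prod_i\frac1{(1-w_i)(1+Xw_i)}.$$

*Proof.* It suffices to take $X=q^{n-m}$ for all $n\geq m$. The Gram–Schmidt decomposition $h=u^*Du$ gives $dh=\prod|D_i|^{2(m-i)}dD\,du$. So the left side is a constant times $\int\mathrm{Den}(X,h)\prod z_i^{\delta_i(h)}dh$, with $z_i=p^{2(m-i)+1}x_i$.

The measure $\mathrm{Den}(X,h)\,dh$ is proportional to the distribution of the Gram matrix of a random integral $n\times m$ matrix. Such a matrix is a random $\gamma\in\mathrm{GL}_n(\mathcal O_{F_p})$ times an upper triangular matrix. The valuations of the diagonal entries of the latter are independent and geometric, with ratios $q^{2(n-i+1)}$.

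So the integral is a constant times $\prod_{i\le m}(1-q^{2(n-i+1)}z_i^2)^{-1}$ times (6.1) at $z_{m+1}=\dots=z_n=1$. The factors with $i\le m<j$ telescope to $(1+q^{n-i+1}z_i)/(1+q^{m-i+1}z_i)$. Substituting $w_i=-q^{m-i+1}z_i$ gives the formula up to a constant. The coefficient of $x^0$ is $1$ on both sides. ∎

Recall that $\mathrm{Den}(0,\cdot)=\mathbf 1$. Multiplication by $\mathrm{val}$ corresponds under $\mathrm{CT}$ to $\sum x_i\partial/\partial x_i$. Lemma 6.5 therefore gives $\mathcal P=\sum_iw_i/(1-w_i)$, and then
$$\mathcal P\cdot\mathrm{CT}\big(\mathrm{Den}(X,\cdot)\big)=\mathrm{CT}\big((\mathrm{val}-X\partial_X)\mathrm{Den}(X,\cdot)\big). \tag{6.2}$$
Lemmas 6.1 and 6.5 also give the known functional equation
$$\mathrm{Den}(X,N)=(-X)^{\mathrm{val}(N)}\,\mathrm{Den}(X^{-1},N). \tag{6.3}$$

# Part 3. Local-to-global

## 7. Non-Archimedean

### 7.1. Local intersection numbers: inert

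*Proof of Theorem A for inert $p$.* Put $\Psi(N)=\deg(\theta\cap[\mathcal D(N)]^{\rm vir})$. Propositions 5.2 and 6.4 give $\mathrm{CT}_e(\Psi)=(\mathcal P\cdot\mathrm{CT}(f_L))_d$ for every orthogonal basis $e$. The recursion in Lemma 6.1 then determines $\Psi$ linearly from $f_L$, as a function of isometry classes. By (4.1), $\Psi(N)$ is $\mathrm{vol}^{(p)}(T)$ times a rational number depending only on $L_p$ and $N_p$. This proves (1).

If $L_p$ is self-dual, then (4.1) and (6.3) show that $f_L$ is a constant multiple of $\mathrm{Den}((-p)^r,\cdot)$. By (6.2), $\Psi$ is the same multiple of $(\mathrm{val}-X\partial_X)\mathrm{Den}$ at $X=(-p)^r$. Using (6.3) again, we find
$$\deg\big(\theta\cap[\mathcal D(T)]^{\rm vir}\big)=\mathrm{vol}^{(p)}(T)\,d_p(1_m)\,p^{r\,\mathrm{val}(T)}\,X\partial_X\mathrm{Den}(X,T)\Big|_{X=\eta(p)^rp^{-r}}. \tag{7.1}$$
Substituting in (1.1) proves (2). ∎

### 7.2. Local intersection numbers: split

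*Proof of Theorem A for split $p$.* Let $\mathfrak p$ be the prime induced by $\mathcal O_F\to\breve{\mathbb Z}_p$, so that $A_0[\mathfrak p^\infty]\cong\mu_{p^\infty}$. Let $N=\mathcal O_F^m$ with the form $T$. The kernel of $x$ on $\mu_{p^\infty}\otimes N_{\mathfrak p}$ is locally constant, by rigidity of groups of multiplicative type. So $\mathcal Z(T)$ is a disjoint union of pieces indexed by the overlattices $N'\supseteq N$ which differ from $N$ only at $\mathfrak p$.

On the piece indexed by $N'$, the map $\mathrm{Lie}(x)$ is the constant map $N\otimes\breve{\mathbb Z}_p\to N'\otimes\breve{\mathbb Z}_p$ followed by the inclusion of a subbundle of $\mathcal L^+$. By the excess formula and specialization, this piece contributes $\mathrm{length}(N'/N)$ times the degree of $\omega_0$ on its generic fiber. In that fiber, $N'_{\mathfrak p}$ is the saturation of $N_{\mathfrak p}$ in $L_{\mathfrak p}$. So Proposition 2.3(2) proves (1). The choice of $\mathfrak p$ does not matter, since $L_p$ and $N_p$ are isometric to their conjugates.

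Suppose $L_p$ is self-dual. An embedding of $N'_p$ is a pair of integral $n\times m$ matrices $(\alpha,\beta)$ with ${}^t\beta\alpha$ equal to the Gram matrix. Saturation means that $\alpha$ is primitive, and then $\beta\mapsto{}^t\beta\alpha$ is a linear surjection. So these embeddings have measure $d_p(1_m)p^{r\,\mathrm{val}(N')}$ if $N'_p$ is integral, and there are none otherwise. This holds for every $r$, so
$$\mathrm{Den}(X,T)=\sum_{N'_p\text{ integral}}X^{\mathrm{length}(N'/N)}.$$
Weighting the terms by the length gives (7.1), and hence (2). ∎

### 7.3. Local intersection numbers: horizontal

*Proof of Theorem B.* Let $m=a$, and let $p$ be any prime. For $z\in\mathcal Z(T)(\mathbb C_p)$, the variety $A_z$ is isogenous to $A_0^m\times(A_0^\sigma)^b$, with the first factor given by $x_z$. We claim that $v_p(\det\mathrm{Lie}\,x_z)$ depends only on the $U(L_p)$-orbit of the embedding $\mathcal O_{F_p}^m\to L_p$ attached to $z$.

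Suppose $z$ and $z'$ give the same orbit. We obtain an $\mathcal O_F$-linear isomorphism $T_pA_z\to T_pA_{z'}$. It is the identity on the first factor and preserves the orthogonal complement. Every $F_p$-linear automorphism of the rational Tate module of $(A_0^\sigma)^b$ comes from a quasi-isogeny of its $p$-divisible group. So our isomorphism comes from a quasi-isogeny $A_z[p^\infty]\to A_{z'}[p^\infty]$ over the ring of integers. By Tate's theorem this is an isomorphism, and it carries $x_z$ to $x_{z'}$. The argument is local, so it also applies when $z$ and $z'$ come from different global data.

Proposition 2.3(2) now gives the horizontal formula. For unramified $p$, subtracting it from Theorem A gives the vertical formula. ∎

## 8. Archimedean

In this section $m=a$, so $r=b$.

### 8.1. Green currents

Let $\mathbb D$ be the space of negative $b$-planes in $V_{\mathbb R}$. Fix $x\in V_{\mathbb R}^m$ with Gram matrix $T$. For $z\in\mathbb D$, write $x=x^++x^-$ with $x^-\in z^m$ and $x^+\in(z^\perp)^m$. Put
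$$u=-T^{-1/2}(x^-,x^-)T^{-1/2}\geq0,\qquad g=4\pi T^{1/2}yT^{1/2}.$$
The special cycle of $x$ is the point $u=0$.

Let $\varphi$ be the Kudla–Millson form [KM] attached to $(x,y)$, normalized to have Gaussian factor $e^{-\operatorname{tr}gu}$. Let $\xi$ be any Green form with $dd^c\xi+\delta_{u=0}=\varphi$ which decreases rapidly in $\operatorname{tr}u$, together with its derivatives. Such forms are obtained by transgression [GS, FH]. Pushing $\xi$ forward at each point of $\mathcal Z(T)(\mathbb C)$ gives a Green current $g_{T,y}$. We set
$$\mathrm{Int}_{\infty,\rm global}(T,y)=\frac12\int_{\mathrm{Sh}(\mathbb C)}g_{T,y}\wedge c_1(\mathcal L)=\frac{\mathrm{vol}(T)}2\int_{\mathbb D}\xi\wedge c_1(\mathcal L).$$

Let $R_s$ be the Riesz distribution on Hermitian $m\times m$ matrices, with Laplace transform $\langle R_s,e^{-\operatorname{tr}gu}\rangle=\det(g)^{-s}$. Thus $R_0=\delta$ and $\det(\partial)R_s=R_{s-1}$. Put
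$$\Omega(g,s)=\det(g)^s\,\big\langle R_s,\det(1+u)^{b+s}e^{-\operatorname{tr}gu}\big\rangle, \tag{8.1}$$
so that $\Omega(g,0)=1$. Shimura's functional equation [Sh, Theorem 3.1] says that $\det(g)^\beta\langle R_\beta,\det(1+u)^{-\alpha}e^{-\operatorname{tr}gu}\rangle$ is symmetric in $\alpha$ and $\beta$. Taking $(\alpha,\beta)=(s,b+s)$ and inverting the Laplace transform gives
$$\det(\partial)^b\big(\det(1+u)^{-s}R_{b+s}\big)=\det(1+u)^{-b-s}R_s. \tag{8.2}$$

### 8.2. Local intersection numbers: Archimedean

For $b=1$, identities of the following kind are due to Garcia and Sankaran [GS] and to Chen [Ch2].

**Proposition 8.1.** *We have $\int_{\mathbb D}\xi\wedge c_1(\mathcal L)=-\frac d{ds}\big|_{s=0}\Omega(g,s)$.*

*Proof.* The section $\det(x\bmod z)$ trivializes $\mathcal L$ on $\mathbb D$, and its squared norm is $\det(T)\det(1+u)$. So $c_1(\mathcal L)=-dd^c\rho$, where $\rho=\log\det(1+u)$. Since $\rho$ vanishes at $u=0$, Stokes' theorem gives $\int\xi\wedge c_1(\mathcal L)=-\int\rho\,\varphi$.

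The form $\varphi$ has top degree. So the product of Howe operators defining it is a power of a determinant. Explicitly, $\varphi$ is a constant times
$$\det(\partial_w)^b\det(\bar\partial_w)^b\,e^{-\operatorname{tr}(gw^*w)}$$
times the invariant volume form. Here $w=x^+T^{-1/2}$ is a square matrix with $w^*w=1+u$. For any function $\Phi$, the chain rule gives $\det(\partial_w)\Phi(w^*w)=\det(w^*)(\det(\partial)\Phi)(w^*w)$, and similarly for $\bar\partial_w$. Hence the displayed function is a constant times $\det(-\partial_u)^b\phi$, where
$$\phi=\det(1+u)^be^{-\operatorname{tr}gu}.$$

The invariant measure on the orbit of $x$ is $dx^+dx^-/dT$. For square matrices, $x^+\mapsto(x^+,x^+)$ takes Lebesgue measure to a multiple of Lebesgue measure on the positive cone. So the invariant measure pushes forward, under $u$, to a multiple of the image of $dx^-$. That image is a multiple of $R_b$. Since $\int\varphi=1=\langle R_b,\det(-\partial)^b\phi\rangle$, the constants multiply to $1$. Thus
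$$\int\rho\,\varphi=\big\langle\det(\partial)^b(\rho R_b),\phi\big\rangle.$$
Differentiating (8.2) at $s=0$ gives $\det(\partial)^b(\rho R_b)=(1-\det(1+u)^{-b})R_0'$. Therefore
$$\int\rho\,\varphi=\langle R_0',\phi\rangle-\langle R_0',e^{-\operatorname{tr}gu}\rangle=\langle R_0',\phi\rangle+\log\det g=\frac d{ds}\Big|_{s=0}\Omega(g,s).\qquad∎$$

*Proof of Theorem C.* By the Leibniz rule,
$$\frac d{ds}\Big|_{s=0}E_T^*(y,s)=\mathrm{vol}(T)\,\Omega'(g,0)+\sum_p\mathrm{vol}^{(p)}(T)\,d_p'(T,0).$$
By Proposition 8.1, the first term is $-2\,\mathrm{Int}_{\infty,\rm global}(T,y)$. By Theorem A, the term at $p\notin\Sigma$ is $-2\,\mathrm{Int}_{p,\rm global}(T)$.

Applying Proposition 2.3 to one matrix represented by $L$ shows that $C\prod_{\ell\notin\Sigma}d_\ell(1_m)$ is rational. Hence every $\mathrm{vol}^{(p)}(T)$ is rational. So the terms at $p\in\Sigma$ lie in $\mathbb Q\log p$. ∎
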